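\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\on}{\operatorname}

\begin{document}

\title[Classification of twists]{Classification of twists and dynamical twists for the Knizhnik-Zamolodchikov associator}
\author{Claude}
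\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group, and $\hbar$ a complex number such that $q=e^{\hbar/2}$ is not a root of unity. We find all solutions of the twist equation for the Knizhnik-Zamolodchikov associator of $G$ at this value of $\hbar$. Equivalently, we find all dimension preserving fiber functors on the representation category of the quantum group $G_q$. They are parametrized by a Belavin-Drinfeld triple and a bicharacter, and are given by the product formula of Etingof, Schedler and Schiffmann. We prove the corresponding result for dynamical twists whose base is a torus containing a regular element. As an application, we determine the Hecke symmetries of $GL_n$ type for every $n$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{EE}, Enriquez and Etingof studied the dynamical twist equation
\begin{equation}\label{DTE}
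J^{12,3}(\la)*J^{1,2}(\la+\hbar h^3)=\Phi^{-1}J^{1,23}(\la)*J^{2,3}(\la),\qquad \la\in\h^*,
\end{equation}
attached to Lie algebras $\h\subset\g$ and an associator $\Phi$. For $\h=\g$ they solved it, proved a uniqueness theorem, and located the poles of the solution when $\Phi$ is the Knizhnik-Zamolodchikov (KZ) associator. There, as in later work such as \cite{Ca}, $\hbar$ is a formal variable. Each solution then has a classical limit, which is a dynamical $r$-matrix. For simple $\g$ these were classified by Belavin and Drinfeld \cite{BD} when $\h=0$, and by Schiffmann \cite{Schi} for abelian $\h$ containing a regular element. They were quantized explicitly by Etingof, Schedler and Schiffmann \cite{ESS}.

For reductive $\g$, the KZ associator is defined at every complex number $\hbar\notin\pi i\QQ$. A solution of (\ref{DTE}) at such a number has no classical limit, and nothing in the equation forces it to come from an $r$-matrix. For $\h=0$, solving the equation means finding all Hopf algebras which have the same tensor category of comodules as $\mathcal O(G_q)$, with the same dimensions.

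In this paper, we solve (\ref{DTE}) at every $\hbar\notin\pi i\QQ$, both for $\h=0$ and for the Lie algebra $\h$ of a torus containing a regular element. The answer is that the formula of \cite{ESS} gives all solutions (Theorem \ref{main}).

More precisely, for $\h=0$ the gauge classes of solutions are in bijection with pairs $(\chi,\tau)$. Here $\chi$ is a bicharacter of the weight lattice, $\tau$ is a partially defined map from simple roots to simple roots, and
$$
\chi(\mu,\mu)=q^{(\mu,\mu)},\qquad \chi(\tau\al,\mu)\chi(\mu,\al)=1 .
$$
These are the equations of \cite{BD} in multiplicative form.

Several special cases were known. For $\h=0$, the group $SL_2$ was treated in \cite{Bi}, and $GL_3$ and $SL_3$ were studied by direct computation in \cite{EO,Oh}. Invariant twists were classified in \cite{NT2}, and unitary twists of $SU_q(n)$ in \cite{NY}; in these two settings only the empty $\tau$ occurs. When $\h$ is a Cartan subalgebra, type $A$ was treated in \cite{EV,Ho}. We know of no earlier proof of the general statement.

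The proof has three steps. First, the pivotal structure gives an automorphism $g$ of any solution. For $\h=0$, an arithmetic argument determines its eigenvalues up to roots of unity. This produces highest weight vectors, and with them a gauge in which $J$ is triangular. Second, the tensor components of $J$ and of $\Theta J$, where $\Theta$ is the quasi-$R$-matrix, span coideal subalgebras. Using a theorem of Heckenberger and Schneider \cite{HS} and a trace identity for $g$, we prove that $\Theta J$ is a nondegenerate tensor. Third, nondegeneracy lets us write $J=(\sT\ot1)(\Theta J)$ for an operator $\sT$, and we show that $\sT$ comes from a map $\tau$ as above. This is the equation of \cite{ABRR}, in the modified form of \cite{ESS}.

The idea of normalizing a twist along Cartan components is used in \cite{NT2}, and that of obtaining a torus from the pivotal structure in \cite{NY}. The proof of Proposition \ref{exist} is adapted from \cite{ESS}. We do not treat roots of unity, nonabelian bases, or nontrivial tori without regular elements.

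\section{Quantum groups and dynamical twists}

\subsection{Notation}

Let $G$ be a connected complex reductive group with maximal torus $T$, weight lattice $X$, dominant weights $X^+$ and Weyl group $W$. Let $\Sigma\supset\Sigma^+\supset\Pi$ be the roots, positive roots and simple roots. Fix a $W$-invariant positive definite rational form on $X$ for which the short roots of each simple factor have square $2$. Fix $\hbar\in\CC\setminus\pi i\QQ$ and put $q^a=e^{a\hbar/2}$.

Let $\cC$ be the category of finite dimensional $X$-graded $U_q(\g)$-modules. It is a semisimple ribbon category with Grothendieck ring $\ZZ[X]^W$. For $\ka\in X^+$, let $V_\ka$ be the simple module with highest vector $v_\ka$, and $V_{-\ka}$ the one with lowest vector $v_{-\ka}$. Let $v^*_{\pm\ka}$ be the dual weight covectors. We write $\ka\gg0$ if $\ka$ is far enough from all walls. Let $\cU_n$ be the algebra of linear operators on $n$-fold tensor products which are natural in each factor. Note that $T=\on{Hom}(X,\CC^\times)\subset\cU_1$.

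\subsection{Models of the category $\cC$}\label{models}

A {\it $q$-form} is a bicharacter $\chi:X\times X\to\CC^\times$ with $\chi(\mu,\mu)=q^{(\mu,\mu)}$. Any two $q$-forms are related by
\begin{equation}\label{change}
\chi'(\mu,\nu)=\chi(\mu,\nu)\,b(\nu,\mu)/b(\mu,\nu)
\end{equation}
for a bicharacter $b$. Define $K_\beta,L_\beta\in T$ by $K_\beta(\mu)=\chi(\beta,\mu)$ and $L_\beta(\mu)=\chi(\mu,\beta)^{-1}$.

Conjugate the standard coproduct by a bicharacter, and multiply the Chevalley generators by scalars and elements of $T$. In this way we fix, for each $\chi$, a model of the tensor category $\cC$ in which
$$
\Delta E_\al=E_\al\ot K_\al+1\ot E_\al,\quad \Delta F_\al=F_\al\ot1+L_\al\ot F_\al,\quad [E_\al,F_{\al'}]=\delta_{\al\al'}(K_\al-L_\al).
$$
Let $U^\pm=\bigoplus U^\pm_\beta$ be the algebras generated by the $E_\al$ and by the $F_\al$. The braiding is $c=\sigma D\Theta$. Here $\sigma$ is the flip, $D$ acts on $V[\mu]\ot V'[\nu]$ by $\chi(\nu,\mu)$, and $\Theta=\sum\Theta_\beta$ with nondegenerate tensors $\Theta_\beta\in U^+_\beta\ot U^-_{-\beta}$, $\Theta_0=1$. Put $\bar\Delta=\Theta\Delta\Theta^{-1}=D^{-1}\Delta^{op}D$; it is given by the formulas for $\Delta$ with $K$ and $L$ exchanged. Put $\Theta_K=\sum\Theta_\beta^{1,3}K_\beta^{(2)}$ and $\Theta_L=\sum\Theta_\beta^{1,3}L_\beta^{(2)}$. Then
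\begin{equation}\label{hex}
\Theta^{12,3}=\Theta_K\Theta^{2,3},\qquad \Theta^{1,23}=\Theta_L\Theta^{1,2},\qquad \Theta^{1,2}\Theta^{12,3}=\Theta^{2,3}\Theta^{1,23}.
\end{equation}

For a word $\mathbf i=(\al_1,\dots,\al_n)$ in $\Pi$, put $E_{\mathbf i}=E_{\al_1}\cdots E_{\al_n}$, define $F_{\mathbf i}$ likewise, and put $b_{\mathbf i}=\prod_{k<l}b(\al_k,\al_l)$. Under (\ref{change}) the new generators are $E'_\al=E_\al b(\cdot,\al)$ and $F'_\al=b(\al,\al)F_\al b(\al,\cdot)^{-1}$, and $\Theta'=b^{-1}\Theta b$. Hence
\begin{equation}\label{words}
E_{\mathbf i}\mapsto b_{\mathbf i}E'_{\mathbf i},\qquad F_{\mathbf i}\mapsto b_{\mathbf i}^{-1}F'_{\mathbf i}
\end{equation}
are linear isomorphisms taking $\Theta$ to $\Theta'$.

We use the following standard facts (see \cite{Lu}, in particular \S23.3).

\begin{itemize}
\item[(V1)] For fixed $\beta$ and $\ka\gg0$, the maps $U^\pm_{\beta}\to V_{\mp\ka}[\beta\mp\ka]$ are bijective. Dually, $y\mapsto v^*_{\pm\ka}(\,\cdot\,y)$ identifies $V_{\pm\ka}[\pm\ka-\beta]$ with $(U^\pm_\beta)^*$.
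\item[(V2)] Every weight vector of $V\in\cC$ is the image of some $v_\ka\ot v_{-\ka'}$ under a morphism. For $\ka,\ka'\gg0$, the map $f\mapsto f(v_\ka\ot\cdot\ot v_{-\ka'})$ is a bijection from $\on{Hom}(V_\ka\ot V\ot V_{-\ka'},\CC)$ to $V[\ka'-\ka]^*$. The same holds with highest and lowest vectors exchanged.
\end{itemize}

\subsection{Dynamical twists}

Let $S\subset T$ be a subtorus with character lattice $\Lambda=X/M$. For $x\in\Lambda$, put $V[x]=\bigoplus_{\mu\in x}V[\mu]$. We call $S$ {\it regular} if $M$ contains no root. Evaluating at $\beta-\beta'$, we see that
\begin{equation}\label{sep}
\beta-\beta'\in M\ \text{ and }\ K_\beta|_M=K_{\beta'}|_M\quad\Longrightarrow\quad\beta=\beta',
\end{equation}
and likewise for $L$. Consider the tensor category of $\Lambda\times\Lambda$-graded spaces, with $(E\ot E')_{x,z}=\bigoplus_yE_{x,y}\ot E'_{y,z}$.

\begin{definition}
A {\it dynamical twist over $S$} is a tensor functor $F$ from $\cC$ to this category such that $\dim F(V)_{x,y}=\dim V[y-x]$. If $S=\{1\}$, we call $F$ a {\it twist}.
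\end{definition}

We write $F$ as a strict functor, and call $x,y$ the left and right {\it labels} of a vector in $F(V)_{x,y}$. Relabelling by $w\in W$ turns $F$ into a dynamical twist over $wS$, which we call a {\it $W$-conjugate} of $F$.

Choose natural isomorphisms $\phi:F(V)_{x,y}\to V[y-x]$. Define invertible $S$-invariant elements $J(x)\in\cU_2$ by $\phi(a\ot a')=J(x)(\phi a\ot\phi a')$, where $x$ is the label between $a$ and $a'$. Then
\begin{equation}\label{tw}
J^{12,3}(x_2)J^{1,2}(x_1)=J^{1,23}(x_1)J^{2,3}(x_2)\quad\text{on}\quad V\ot V'[x_2-x_1]\ot V''.
\end{equation}
Conversely, such a family $J$ defines $F$, and a change of $\phi$ is a gauge transformation. When we omit the arguments $x_i$, we regard $J$ as an operator on labelled vectors which keeps the two outer labels.

Identify $F(V^*)_{y,x}$ with $F(V)_{x,y}^*$ using the coevaluation $\CC\to V\ot V^*$. The pivotal evaluation $V\ot V^*\to\CC$ then becomes $a\ot a^*\mapsto a^*(ga)$. This defines a tensor automorphism $g$ of $F$, which commutes with all tensor automorphisms. For $J=1$ it is $q^{2\rho}$. Since $F$ takes quantum traces to traces weighted by $g$, we have
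\begin{gather}
\sum_y\on{tr}\big(g|F(V)_{x,y}\big)=\dim_qV=\sum_\mu\dim V[\mu]\,q^{(2\rho,\mu)},\label{qdim}\\
\on{tr}_2\big((1\ot g)F(c_{V_\la,V_\la})\big)=q^{(\la,\la+2\rho)}.\label{ribbon}
\end{gather}

\subsection{Coideal subalgebras}

For $w\in W$, let $N(w)=\{\beta\in\Sigma^+:(\beta,w\rho)<0\}$.

\begin{theorem}[\cite{HS}, Theorem 7.3]\label{HS}
Let $B\subset U^\pm$ be an $X$-graded subalgebra such that $\CC[T]B$ is a left or right coideal. Then there are $w\in W$ and elements $e_\beta\in U^\pm_\beta$, $\beta\in\pm\Sigma^+$, such that:

(a) $B$ is generated by the $e_\beta$ with $\beta\in\pm N(w)$;

(b) $U^\pm$ is a free right $B$-module, with a homogeneous basis containing the other $e_\beta$;

(c) if $n=-\langle\mu,\beta^\vee\rangle\ge0$, then $e_\beta^n$ maps $V[\mu]$ onto $V[s_\beta\mu]$ for all $V\in\cC$.
\end{theorem}

The statement in \cite{HS} is that, for $q$ not a root of unity, every right coideal subalgebra of the Borel part containing the Cartan part is generated over the Cartan part by Lusztig's root vectors for a reduced word of some $w$. Extending this word to one for the longest element $w_0$, we get (b) from the PBW theorem. Property (c) holds because root vectors are conjugate to Chevalley generators under the braid group. The other three cases follow by applying the antipode and the Chevalley involution. A change of model does not affect the statement.

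\section{Belavin-Drinfeld twists}

\subsection{Belavin-Drinfeld data}

\begin{definition}
A {\it Belavin-Drinfeld datum over $S$} consists of a $q$-form $\chi$, a subset $\Gamma\subset\Pi$, a map $\tau:\Gamma\to\Pi$ with $\tau\al-\al\in M$, and functions $z_\al:\Lambda\to\CC^\times$, $\al\in\Gamma$, such that
\begin{equation}\label{z}
z_\al(x)=\chi(\tau\al,\mu)\chi(\mu,\al)\,z_\al(x+\mu)\qquad(\mu\in X).
\end{equation}
\end{definition}

Put $b(\al,\mu)=z_\al(x+\mu)/z_\al(x)$. The equality $b(\al,\tau\al')=b(\al,\al')$ gives
\begin{equation}\label{isom}
\chi(\tau\al,\tau\al')=\chi(\al,\al')\,b(\al',\al)/b(\al,\al').
\end{equation}
Symmetrizing, we get $(\tau\al,\tau\al')=(\al,\al')$. If $S=\{1\}$, then $\tau$ has no cycles, since the sum $\beta$ of a cycle would satisfy $\chi(\beta,\beta)^2=1$. So in that case $(\Gamma,\tau\Gamma,\tau)$ is a Belavin-Drinfeld triple.

For a word $\mathbf i=(\al_1,\dots,\al_n)$ in $\Gamma$, let $z_{\mathbf i}(x)=\prod_kz_{\al_k}(x+\al_{k+1}+\dots+\al_n)$. Set
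$$
\sT_xE_{\mathbf i}=z_{\mathbf i}(x)E_{\tau\mathbf i},\qquad \sT'_xF_{\tau\mathbf i}=z_{\mathbf i}(x)F_{\mathbf i},
$$
and let $\sT_x,\sT'_x$ kill all other words. We have $z_{\mathbf i}(x)=b_{\mathbf i}\prod_k z_{\al_k}(x)$. So (\ref{isom}) and (\ref{words}), applied to the subdiagram $\Gamma$, show that $\sT_x,\sT'_x$ are well defined on $U^+,U^-$, and that $(\sT_x\ot1)\Theta=(1\ot\sT'_x)\Theta$. By construction,
\begin{equation}\label{mult}
\sT_x(aa')=\sT_{x+\beta}(a)\,\sT_x(a')\qquad(a'\in U^+_\beta),
\end{equation}
and the same holds for $\sT'$ with $a'\in U^-_{-\beta}$.

\subsection{The twist associated to a datum}

Grade $U^\pm$ by $\deg\beta=(2\rho,\beta)$. We look for $J(x)=\sum_{n\ge0}J_n(x)$, with $J_0=1$ and $J_n(x)\in U^+_n\ot U^-_{-n}$, such that
\begin{equation}\label{ABRR}
J(x)=(\sT_x\ot1)(\Theta J(x)).
\end{equation}
This expresses $((1-\sT_x)\ot1)J_n(x)$ through the $J_m(x)$ with $m<n$. Replace $z$ by $sz$, where $s$ is a variable. Then (\ref{ABRR}) has a unique solution $J^s$, and each $J^s_n(x)$ is a rational function of $s$, regular at $0$.

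We call the datum {\it admissible} if none of these functions has a pole at $s=1$, and we then put $J_{\chi,\tau,z}=J^s|_{s=1}$. Thus $(\chi,\tau,sz)$ is admissible for all but countably many $s$. If $\tau$ has no cycles, the datum is always admissible. For $S=\{1\}$ we get the finite product
$$
J_{\chi,\tau,z}=(\sT\ot1)(\Theta)\cdot(\sT^2\ot1)(\Theta)\cdots .
$$

\begin{proposition}\label{exist}
For an admissible datum, $J_{\chi,\tau,z}$ is a dynamical twist.
\end{proposition}

{\em Proof.} It suffices to prove (\ref{tw}) for $J=J^s$ over $\CC[[s]]$. Consider operators on labelled triple tensor products which keep the outer labels and, for given inner labels $x_1,x_2$, lie in $\prod U^+_\beta\ot\cU_1\ot U^-_{-\gamma}$. The $(\beta,\gamma)$ component moves the inner labels to $x_1+\beta$, $x_2+\gamma$. Let $\sT_{(1)}$ apply $\sT_{x_1}$ to the first factor, and $\sT'_{(3)}$ apply $\sT'_{x_2}$ to the third. By (\ref{mult}), these are commuting algebra endomorphisms. Put
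$$
\mathsf A(Y)=\sT_{(1)}(\Theta^{1,23}Y),\qquad \mathsf B(Y)=\sT'_{(3)}(\Theta^{12,3}Y).
$$
By (\ref{hex}),
\begin{align*}
\mathsf{AB}(Y)&=\sT_{(1)}(\Theta_L)\cdot\sT_{(1)}\sT'_{(3)}(\Theta^{1,2}\Theta^{12,3}Y),\\
\mathsf{BA}(Y)&=\sT'_{(3)}(\Theta_K)\cdot\sT_{(1)}\sT'_{(3)}(\Theta^{2,3}\Theta^{1,23}Y).
\end{align*}
The second factors agree by (\ref{hex}). The first factors agree because (\ref{z}) gives $L_\beta(\mu)\sT_x=K_{\tau\beta}(\mu)\sT_{x+\mu}$ on $U^+_\beta$, for $\beta\in\ZZ\Gamma$. So $\mathsf A$ and $\mathsf B$ commute.

As an operator on labelled vectors, $J=\prod_{n\ge1}(\sT^n\ot1)\Theta=\prod_{n\ge1}(1\ot\sT'^{\,n})\Theta$. Hence $\mathsf A^n(Y)\to J^{1,23}\varepsilon_1(Y)$ and $\mathsf B^n(Y)\to J^{12,3}\varepsilon_3(Y)$ in the $s$-adic topology, where $\varepsilon_i$ is the counit in the $i$th factor. The limit of $\mathsf A^n\mathsf B^n(1)=\mathsf B^n\mathsf A^n(1)$ is (\ref{tw}). \hfill\qed\medskip

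\subsection{The classification}

\begin{theorem}\label{main}
1. Every twist is isomorphic to $J_{\chi,\tau,1}$ for exactly one pair $(\chi,\tau)$ such that $\chi(\tau\al,\mu)\chi(\mu,\al)=1$ for all $\al\in\Gamma$, $\mu\in X$.

2. The automorphism group of this twist is $\{t\in T:\ \tau\al(t)=\al(t)\text{ for all }\al\in\Gamma\}$.

3. Let $S$ be regular. Every dynamical twist over $S$ has a $W$-conjugate which is isomorphic to $J_{\chi,\tau,z}$ for an admissible datum.
\end{theorem}

The proof occupies Sections \ref{s:normal}--\ref{s:proof}.

\medskip\noindent
{\bf Remark.} Every Belavin-Drinfeld triple occurs in part 1: take $\chi=q^{2r_0}$, where $r_0$ solves the linear equations of \cite{BD}. For given $\tau$, the possible $\chi$ form a torsor over the group of alternating bicharacters of $X/\sum\ZZ(\tau\al-\al)$. This group can be disconnected. For the Cremmer-Gervais triple of $SL_3$ it has order $3$.

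\section{The triangular form of a twist}\label{s:normal}

\subsection{Graded twists}

Let $\deg:X\to\ZZ$ be any homomorphism which is positive on $\Sigma^+$. A {\it grading of type $\deg$} on $F$ is a $\ZZ$-grading of the spaces $F(V)_{x,y}$, natural and compatible with tensor products, whose graded dimensions are those of $V[y-x]$.

\begin{proposition}\label{normal}
Suppose that $F$ has a grading of type $\deg$. Then there are a $q$-form $\chi$ and a degree preserving choice of $\phi$ such that, in the model $\chi$,
$$
J(x)\in1+\prod_{n>0}U^+_n\ot U^-_{-n}\quad\text{for all }x.
$$
\end{proposition}

{\em Proof.} {\it Step 1: extremal vectors.} Let $\iota:V_{\ka+\ka'}\to V_\ka\ot V_{\ka'}$ be the morphism with $v_{\ka+\ka'}\mapsto v_\ka\ot v_{\ka'}$. We use the same letter for lowest vectors. The part of degree $\deg\ka$ of $F(V_\ka)_{x,x+\ka}$ is a line $\ell_\ka(x)$, and $F(\iota)$ identifies $\ell_{\ka+\ka'}(x)$ with $\ell_\ka(x)\ot\ell_{\ka'}(x+\ka)$. So the nonzero vectors of these lines are the morphisms of a category with set of objects $\Lambda$.

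This category is cancellative and has common multiples. Its groupoid of fractions is a central extension by $\CC^\times$ of the action groupoid of $X$ on $\Lambda$, so it is equivalent to a central extension of $M$. A change of model (\ref{change}) multiplies the commutator of this extension by the restriction of an arbitrary alternating bicharacter of $X$. As $\wedge^2M\subset\wedge^2X$, we can choose $\chi$ so that the extension is abelian, hence split. We obtain bases $\xi_\ka$ of the lines such that $F(\iota)\xi_{\ka+\ka'}=\xi_\ka\ot\xi_{\ka'}$. We omit their labels, which are determined by the neighbouring factors.

Normalize $\on{ev}_\ka:V_\ka\ot V_{-\ka}\to\CC$ by $v_\ka\ot v_{-\ka}\mapsto1$. Let $\xi_{-\ka}\in F(V_{-\ka})$ be the vectors of lowest degree with $F(\on{ev}_\ka)(\xi_\ka\ot\xi_{-\ka})=1$. Composing two evaluations, we get $F(\iota)\xi_{-\ka-\ka'}=\xi_{-\ka}\ot\xi_{-\ka'}$.

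{\it Step 2: the gauge.} For $a\in F(V)_{x,y}$, define $\phi(a)\in V$ by requiring that
\begin{equation}\label{phi}
f(v_\ka\ot\phi(a)\ot v_{-\ka'})=F(f)(\xi_\ka\ot a\ot\xi_{-\ka'})
\end{equation}
for all $\ka,\ka'$ and all morphisms $f:V_\ka\ot V\ot V_{-\ka'}\to\CC$. Neither side changes if we replace $(\ka,\ka')$ by $(\ka+\nu,\ka'+\nu)$ and $f$ by $\on{ev}_\nu(1\ot f\ot1)(\iota\ot1\ot\iota)$. So by (V2), the vector $\phi(a)$ exists and is unique. The map $\phi$ is natural, preserves the degree, takes values in $V[y-x]$, and is the identity for $V=\CC$. Composing $f$ with $\iota$, we get
\begin{equation}\label{outer}
\phi(\xi_\nu\ot a)=v_\nu\ot\phi(a),\qquad \phi(a\ot\xi_{-\nu})=\phi(a)\ot v_{-\nu}.
\end{equation}
So the image of $\phi$ contains every $v_\ka\ot v_{-\ka'}$. By (V2) and naturality, $\phi$ is surjective. By the condition on dimensions, it is bijective.

{\it Step 3: triangularity.} By (\ref{outer}), $J=J(x)$ satisfies
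$$
J^{12,3}(v_\nu\ot v\ot v')=v_\nu\ot J(v\ot v'),\qquad J^{1,23}(v\ot v'\ot v_{-\nu})=J(v\ot v')\ot v_{-\nu}.
$$
Let $u\in\cU_1$ satisfy $u(v_\nu\ot v)=v_\nu\ot uv$ for all $\nu,v$. The elements of $\prod U^+_\beta$ have this property, and we claim that there are no others. Indeed, $u$ commutes with the maps
$$
V_{-\nu-\ka}\to V_{-\ka},\qquad v\mapsto(\on{ev}_\nu\ot1)(v_\nu\ot\iota v),
$$
which are $U^+$-linear and preserve lowest vectors. By (V1), there is $u'\in\prod U^+_\beta$ with $u'v_{-\ka}=uv_{-\ka}$ for all $\ka$. Then $u-u'$ kills all $v_\nu\ot v_{-\ka}$, so $u=u'$ by (V2).

Thus the first factor of $J$ lies in $\prod U^+_\beta$. Symmetrically, the second lies in $\prod U^-_{-\gamma}$. Finally, $J$ has degree zero, and its constant term is $1$ by (\ref{outer}). \hfill\qed\medskip

\noindent
{\bf Remark.} If $S=\{1\}$, the form $\chi$ in Step 1 is unique, and the choices of $(\xi_\ka)$ form a $T$-torsor. So the grading determines $\phi$ up to composition with an arbitrary element of $T$.

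\begin{lemma}\label{mirror}
Let $J$ be as above, and let $0\ne y\in V_{-\nu}$ be an $S$-weight vector of degree $n-\deg\nu$.

1. The vector $J(x)(v_{-\ka}\ot y)$ has a nonzero component in the summand $V_{-\ka-\nu}$.

2. If $n>0$ and $\ka\gg0$ (depending only on $n$), it does not lie in that summand.
\end{lemma}

{\em Proof.} These are statements about the vector $\xi_{-\ka}\ot\phi^{-1}(y)$, so they can be checked in any gauge. Step 2, with highest and lowest vectors exchanged, gives a gauge $\phi'$ with $\phi'(\xi_{-\ka}\ot a)=v_{-\ka}\ot\phi'(a)$. So it suffices to consider $v_{-\ka}\ot y'$, where $y'\neq0$ has the degree of $y$. An element of $U^-$ takes this vector to $v_{-\ka}\ot v_{-\nu}$, which proves 1. For $0\neq u\in U^+_n$ and $\ka\gg0$, the vector $u(v_{-\ka}\ot v_{-\nu})$ has a nonzero component in $V_{-\ka}\ot v_{-\nu}$, by (V1). This proves 2. \hfill\qed

\subsection{Existence of principal gradings}

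A grading of type $\deg\mu=(2\rho,\mu)$ is {\it principal} if it has the following property. Fix $V$, $\mu$ and integers $m,n$. If $g$ has the eigenvalue $q^m$ on the degree $n$ part of $F(V)_{x,x+\mu}$ for every $x$, then $m=n$.

\begin{proposition}\label{principal}
1. If $S=\{1\}$, the eigenvalues of $g$ on $F(V)$ are, up to roots of unity, the numbers $q^{(2\rho,\mu)}$, where $\mu$ runs over the weights of $V$ with multiplicity. So the generalized eigenspaces of $g$ define a principal grading.

2. If $S$ is regular, some $W$-conjugate of $F$ has a principal grading.
\end{proposition}

{\em Proof.} Proof of 1. The eigenvalues of $g$ generate a subgroup $A\subset\CC^\times$. It is finitely generated, because $X^+$ is a finitely generated monoid. Write $A=A_0\times\ZZ^r$ with $A_0$ finite. Taking the multiset of eigenvalues defines a ring homomorphism $\ZZ[X]^W\to\ZZ[A]$. Each character $\zeta$ of $A_0$ then gives a homomorphism
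$$
e_\zeta:\ZZ[X]^W\to\overline\ZZ[t_1^{\pm1},\dots,t_r^{\pm1}].
$$
Extend it to a homomorphism from $\ZZ[X]$ to an algebraic closure of $\QQ(t)$, and let $y_\mu$ be the image of $e^\mu$. We claim that
\begin{equation}\label{kron}
y_\mu=\epsilon_\zeta(\mu)\,t^{\psi_\zeta(\mu)},
\end{equation}
where $\epsilon_\zeta(\mu)$ is a root of unity and $\psi_\zeta(\mu)\in\QQ^r$.

Specialize the $t_i$ to numbers of modulus $1$. Then $e_\zeta$ becomes evaluation at some $h\in T$, and $|\on{ch}V(h)|\le\dim V$ for all $V$. By the Weyl character formula, $\sum_{\nu\in W\mu}e^{n\nu}$ is a signed sum of at most $|W|$ irreducible characters, whose dimensions grow polynomially in $n$. Hence the power sums $\sum_\nu\nu(h)^n$ grow at most polynomially. So $|\nu(h)|\le1$ for all $\nu\in X$, and therefore $|\nu(h)|=1$.

Thus all roots of the polynomial $\prod_{\nu\in W\mu}(u-y_\nu)\in\overline\ZZ[t^{\pm1}][u]$ have modulus $1$ when $|t_i|=1$. The same holds for its Galois conjugates, which correspond to other $\zeta$. Their product has integer coefficients, and has Mahler measure $1$ by Jensen's formula. By Boyd's form of Kronecker's theorem \cite{Bo}, such a polynomial is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at monomials. This proves (\ref{kron}). We fix compatible roots of the $t_i$, so that $\epsilon_\zeta$ and $\psi_\zeta$ are homomorphisms.

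Two homomorphisms from $\ZZ[X]$ to a domain which agree on $\ZZ[X]^W$ differ by an element of $W$. Suppose that the order of $\zeta'/\zeta$ is a power of a prime $p$. Then $e_\zeta$ and $e_{\zeta'}$ agree modulo a maximal ideal of $\overline\ZZ$ above $p$. Roots of unity stay nonzero modulo this ideal, so (\ref{kron}), read in $\overline{\mathbb F}_p[\QQ^r]$, shows that $\psi_\zeta$ and $\psi_{\zeta'}$ are $W$-conjugate. Treating one prime at a time, we see that all $\psi_\zeta$ are $W$-conjugate.

For $\zeta=1$ and $t=1$ we get $\sum_\mu\dim V[\mu]\epsilon_1(\mu)=\dim V$, so $\epsilon_1=1$. Hence the classes of the eigenvalues of $g$ in $\QQ^r\subset\CC^\times\ot\QQ$ are the $\psi_1(\mu)$. Now let $\zeta$ be the inclusion of $A_0$, and give the $t_i$ their values in $A$. Then $e_\zeta=\dim_q$ by (\ref{qdim}). So $\psi_\zeta(\mu)$ is the class of $q^{(2\rho,w\mu)}$ for some $w\in W$. Since $\psi_1$ is conjugate to $\psi_\zeta$, this proves 1.

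\smallskip
Proof of 2. After passing to a $W$-conjugate, there is a homomorphism $\deg:\Lambda\to\ZZ$ which is positive on $\Sigma^+$. Put $F(V)_{x,y}$ in degree $\deg(y-x)$ and apply Proposition \ref{normal}. The eigenvalues of $g$ on the lines $\ell_\ka(x)$ form a $1$-cocycle. So they equal $d(\nu+\ka)/d(\nu)$, $\nu\in x$, for a function $d:X\to\CC^\times$ which is an eigenfunction of the translations by $M$. By (\ref{phi}), $g$ acts on $V[\mu]$ with left label $x$ by $d(\nu+\mu)/d(\nu)$. Then (\ref{qdim}) reads
$$
\sum_\mu\dim V[\mu]\,d(\nu+\mu)=\dim_qV\cdot d(\nu).
$$
So $d$ is a linear functional on the coordinate ring of the fiber of $T\to T/W$ through $q^{2\rho}$. This fiber is reduced, since $W$ acts freely on it. Hence $d(\nu)=\sum_wa_wq^{(2w\rho,\nu)}$.

Choose $w$ with $a_w\neq0$. Then $d_0(\nu)=d(\nu)q^{-(2w\rho,\nu)}$ is a function on $\Lambda$, and is a combination of characters with nonzero constant term. The operator $g\,d_0(x)/d_0(y)$ on $F(V)_{x,y}$ is a tensor automorphism of $F$, and acts on $V[\mu]$ by $q^{(2w\rho,\mu)}$. Put its $q^n$-eigenspace in degree $n$. If $d_0(x+\mu)=q^{m-n}d_0(x)$ for all $x$, comparing constant terms gives $m=n$. So after relabelling by $w^{-1}$ the grading is principal. \hfill\qed

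\section{The coideal subalgebras associated to a twist}

In this section, $F$ has a principal grading, $J$ is as in Proposition \ref{normal}, and $\wt J(x)=\Theta J(x)$. By (\ref{hex}) and (\ref{tw}),
\begin{align}
(\bar\Delta\ot1)(\wt J)\,\wt J^{1,2}&=\Theta^{2,3}\wt J^{1,23}J^{2,3},\label{tw2}\\
\wt J^{12,3}J^{1,2}&=\Theta_K\,(1\ot\bar\Delta)(J)\,\wt J^{2,3}.\label{tw3}
\end{align}

\subsection{Tensor components}

For $\eta$ in the graded dual of $U^-$, put $j_x(\eta)=(1\ot\eta)J(x)$ and $\wt j_x(\eta)=(1\ot\eta)\wt J(x)$. Let $\cG(x)\subset U^+\times U^+$ be the space of all pairs $(\wt j_x(\eta),j_x(\eta))$. It is graded by $\Lambda$ and by the degree. Let $\wt B^+$ and $B^+$ be its two projections, and let $B^-\subset U^-$ be the span of the second components of $J(x)$. For $\mu\in X$, let $k_\mu,l_\mu$ be the automorphisms of $U^+$ acting on $U^+_\beta$ by $K_\beta(\mu),L_\beta(\mu)$.

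\begin{proposition}\label{legs}
1. $\cG(x)=(l_\mu,k_\mu)\,\cG(x+\mu)$ for all $\mu\in X$.

2. If $p\in\cG(x)$ has $\Lambda$-weight $\gamma$, then $\cG(x+\gamma)\,p\subset\cG(x)$.

3. The spaces $\wt B^+,B^+,B^-$ do not depend on $x$, and satisfy the hypotheses of Theorem \ref{HS}. The space $\CC[T]\wt B^+$ is a left coideal.
\end{proposition}

{\em Proof.} Let $y\in V_{-\ka}[\gamma-\ka]$ and $\eta'=v^*_{-\ka}(\,\cdot\,y)$. Apply $1\ot\eta'\ot\eta$ to (\ref{tw}) and (\ref{tw2}), with $x_1=x$ and $x_2=x+\gamma-\ka$. Since $v^*_{-\ka}E_\al=0$, we get
\begin{equation}\label{prod}
k_{-\ka}(j_{x_2}(\eta))\,j_x(\eta')=j_x(\eta''),\qquad l_{-\ka}(\wt j_{x_2}(\eta))\,\wt j_x(\eta')=\wt j_x(\eta''),
\end{equation}
with the same functional $\eta''(u)=(\eta'\ot\eta)(\Delta(u)J(x_2))$ in both equations.

First take $y=v_{-\ka}$, so that $j_x(\eta')=\wt j_x(\eta')=1$. By (V1), we may write a homogeneous $\eta\ne0$ as $v^*_{-\nu}(\,\cdot\,y')$. Then $\eta''(u)=v^*_{-\ka-\nu}(uy'')$, where $y''$ is the component of $J(x_2)(v_{-\ka}\ot y')$ in $V_{-\ka-\nu}$. By Lemma \ref{mirror}, $\eta''\neq0$. So the homogeneous map $\eta\mapsto\eta''$ is bijective. This proves 1 for $\mu=-\ka$, and hence for all $\mu$. For general $y$, (\ref{prod}), part 1 and (V1) give 2.

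Let us prove 3. The space $B^+$ is $\Lambda$-graded, and by 1 it is stable under $k_\mu$ for $\mu\in M$. By (\ref{sep}) it is $X$-graded. So it is independent of $x$ by 1, and is a subalgebra by 2. The same argument applies to $\wt B^+$.

For $B^-$, apply $v_\ka^*(\,\cdot\,y)$, $y\in V_\ka$, to the middle factor of (\ref{tw}). With $y=v_\ka$, we find that the automorphism acting on $U^-_{-\gamma}$ by $L_\gamma(\ka)$ maps $B^-(x)$ into $B^-(x+\ka)$. It is onto, because in degree $-n$ both spaces have dimension $\on{rank}J_n=\dim B^+_n$. As before, $B^-$ is $X$-graded and independent of $x$, and general $y$ shows that it is a subalgebra.

Finally, $J^{12,3}=J^{1,23}J^{2,3}(J^{1,2})^{-1}$ has its first components in $B^+$, so $B^+$ is a right coideal. Similarly $B^-$ is a left coideal. By (\ref{tw2}), $\wt B^+$ is a right coideal for $\bar\Delta=D^{-1}\Delta^{op}D$. So $\CC[T]\wt B^+$ is a left coideal for $\Delta$. \hfill\qed

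\subsection{Nondegeneracy of $\Theta J$}

Let $N_+=N(w_+)$ and $N_-=N(w)$ be the sets which Theorem \ref{HS} attaches to $\wt B^+$ and $B^-$. Put $\Psi=N_+\cup(-N_-)$. For $\beta\in\Psi$, let $e_\beta$ be the corresponding generator of $\wt B^+$ or $B^-$.

\begin{lemma}\label{cover}
$N_+\cup N_-=\Sigma^+$. Consequently $\Psi=w\Sigma^+\cup(N_+\cap N_-)$.
\end{lemma}

{\em Proof.} Let $\beta\in\Sigma^+\setminus N_-$. By Theorem \ref{HS}(b), there is a functional $\eta\ne0$ supported on $U^-_{-\beta}$ which vanishes on $U^-B^-_{<0}$. Then $\wt j_x(\eta)=(1\ot\eta)\Theta$ is a nonzero element of $\wt B^+$ of weight $\beta$. So $\beta$ is a sum of elements of $N_+$, and $(\beta,w_+\rho)<0$. For the second claim, note that $w\Sigma^+=(\Sigma^+\setminus N_-)\cup(-N_-)$. \hfill\qed

\begin{lemma}\label{stable}
For $\la\in X^+$, the space $\cN=\{v\in V_\la:\ v_\la^*(\wt B^+v)=0\}$ is stable under $T$, $\wt B^+$ and $B^-$.
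\end{lemma}

{\em Proof.} Only the last claim needs proof. Let $v\in\cN$ be a weight vector, and apply $v^*_\la(\,\cdot\,v)$ to the middle factor of (\ref{tw3}). The right side gives zero, since $v_\la^*F_\al=0$. Therefore
$$
(1\ot v_\la^*)\,\Delta(a)\,J(x)(1\ot v)=0\qquad(a\in\wt B^+).
$$
By Proposition \ref{legs}, $\Delta(a)-1\ot a\in U^+_{>0}\ot\CC[T]\wt B^+$. Induction on $n$ now gives $J_n(x)(1\ot v)\in U^+_n\ot\cN$. \hfill\qed

\begin{lemma}\label{dominant}
If $\mu\in X$ and $(\mu,\beta)\ge0$ for all $\beta\in\Psi$, then $\mu$ is dominant.
\end{lemma}

{\em Proof.} Let $\la$ be the dominant conjugate of $\mu$, and $0\ne v\in V_\la[\mu]$. For $\beta\in\Psi$ we have $|\mu+\beta|>|\la|$, so $e_\beta v=0$. Hence $\wt J(v\ot y)=v\ot y$ and $J(y\ot v)=y\ot v$ for all $y$ and all labels. So $F(c)=J^{-1}\sigma D\wt J$ takes $v\ot y$ to $L_\mu^{-1}y\ot v$.

Apply (\ref{ribbon}) to $v$ with right label $x$. We get $L_\mu^{-1}gv=q^{(\la,\la+2\rho)}v$, where $g$ acts on the copy of $v$ with left label $x$. Thus $gv=q^{(2\rho,\la)}v$ for every $x$. But $v$ has degree $(2\rho,\mu)$, and the grading is principal. So $(2\rho,\mu)=(2\rho,\la)$, and $\mu=\la$. \hfill\qed

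\begin{proposition}\label{nondeg}
$\wt B^+=U^+$.
\end{proposition}

{\em Proof.} Put $w'=w_+w_0$, so that $N(w')=\Sigma^+\setminus N_+$. By Lemma \ref{cover}, $N(w')\subset N(w)$. So $N_+\cap N_-$ consists of the positive roots whose walls separate $w\rho$ from $w'\rho$. The reflections in these walls generate $wW_Iw^{-1}$, where $W_I$ is generated by the letters of a reduced word for $w^{-1}w'$.

Let $\la_0\in X^+$ have stabilizer $W_I$. Then $w\la_0$ is orthogonal to $N_+\cap N_-$, so it pairs nonnegatively with $\Psi$. By Lemma \ref{dominant}, $w\la_0=\la_0$. Hence $w\in W_I$, and the reflections $s_\beta$, $\beta\in N_+\cap N_-$, generate $W_I$.

Suppose that a simple root $\al$ is not in $N_+$. Let $\la\in X^+$ be regular, and let $\mathcal E$ be the set of $\nu\in W\la$ with $V_\la[\nu]\subset\cN$. Clearly $\la\notin\mathcal E$. No positive multiple of $\al$ is a weight of $\wt B^+$, so $s_\al\la\in\mathcal E$. By Lemma \ref{stable} and Theorem \ref{HS}(c),
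$$
\nu\in\mathcal E,\quad\beta\in\Psi,\quad(\nu,\beta)<0\quad\Longrightarrow\quad s_\beta\nu\in\mathcal E.
$$
Since $\Psi\supset w\Sigma^+$, an element of $\mathcal E$ which maximizes $(\nu,w\rho)$ must be $w\la$. Since $\Psi\supset\pm(N_+\cap N_-)$, the set $\mathcal E$ is $W_I$-stable. As $w\in W_I$, we get $\la\in\mathcal E$, a contradiction. So $\wt B^+$ contains every $E_\al$. \hfill\qed

\section{Proof of Theorem \ref{main}}\label{s:proof}

\subsection{Construction of the datum}\label{datum}

Let $S$ be trivial or regular. By Proposition \ref{principal}, we may assume that $F$ has a principal grading. By Proposition \ref{nondeg}, $\wt j_x$ is surjective, so it is bijective in each degree. Put $\sT_x=j_x\wt j_x^{-1}$. Then (\ref{ABRR}) holds, and $\cG(x)$ is the graph of $\sT_x$. By Proposition \ref{legs}, the operators $\sT_x$ satisfy (\ref{mult}) and
\begin{equation}\label{equiv}
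\sT_x\,l_\mu=k_\mu\,\sT_{x+\mu}.
\end{equation}
They also preserve the $\Lambda$-weight and the degree.

Let $\Gamma$ be the set of $\al\in\Pi$ with $\sT_xE_\al\neq0$; it does not depend on $x$. Any weight $\beta$ occurring in $\sT_xE_\al$ satisfies $\beta-\al\in M$ and $K_\beta|_M=L_\al|_M$. By (\ref{sep}) there is only one such weight; call it $\tau\al$. The computation (\ref{isom}) uses only these two conditions, so $(\tau\al,\tau\al')=(\al,\al')$. In particular, the $\tau\al$ are linearly independent.

By (\ref{mult}), the weights of $B^+=\sT_xU^+$ lie in the monoid generated by the $\tau\al$. So $\tau\al$ is not a sum of two nonzero weights of $B^+$, and Theorem \ref{HS}(a) shows that it is a positive root. Moreover,
$$
(2\rho,\tau\al)=(2\rho,\al)=(\al,\al)=(\tau\al,\tau\al),
$$
so it is simple. Write $\sT_xE_\al=z_\al(x)E_{\tau\al}$. Then (\ref{equiv}) gives (\ref{z}). Thus $(\chi,\tau,z)$ is a Belavin-Drinfeld datum, and by (\ref{mult}) the $\sT_x$ are the operators attached to it.

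\subsection{Proof of 1 and 2}

Let $S=\{1\}$. Since $\tau$ has no cycles, (\ref{ABRR}) has only one solution, so $J=J_{\chi,\tau,z}$. Composing $\phi$ with $t\in T$ multiplies $z_\al$ by $(\tau\al-\al)(t)$. The elements $\tau\al-\al$ are linearly independent, so we can arrange that $z=1$.

The grading of Proposition \ref{principal} is canonical. By the remark after Proposition \ref{normal}, the pair $(\chi,\tau)$ just constructed depends only on the isomorphism class of $F$. It remains to check that for $F$ given by $J=J_{\chi,\tau,1}$ the construction returns $(\chi,\tau)$.

This $F$ has the obvious grading by $(2\rho,\mu)$, which $g$ preserves. Choose a cocharacter $h:\CC^\times\to T$ which is positive on all $\tau\al-\al$. Conjugation by $h(s)$ contracts $J$ to $1$ as $s\to0$, so $h(s)gh(s)^{-1}\to q^{2\rho}$. Hence the only eigenvalue of $g$ in degree $n$ is $q^n$, and the obvious grading is the canonical one. Since $J$ fixes $v_\ka\ot v$ and $v\ot v_{-\ka}$, we may take $\xi_{\pm\ka}=v_{\pm\ka}$ in the model $\chi$, and then $\phi$ is the identity. So we recover $\chi$, $J$, $\sT$ and $\tau$. This proves 1.

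An automorphism of $F$ commutes with $g$, so it acts on the vectors $\xi_{\pm\ka}$ through an element $t\in T$. By (\ref{phi}) it is equal to $t$. Such an element preserves $J$ if and only if it commutes with $\sT$. This proves 2.

\subsection{Proof of 3}

We must show that the datum of Section \ref{datum} is admissible and gives $J$, even if $1-\sT_x$ is not invertible. We prove by induction on $n\ge1$ that, for all $x$, the function $J^s_n(x)$ is regular at $s=1$ with value $J_n(x)$. Call $x$ {\it good} if $1-\sT_x$ is invertible on $U^+_n$. For good $x$ the claim follows from (\ref{ABRR}).

Let $x$ be arbitrary and $\ka=2m\rho$. If $\beta_1,\dots,\beta_p$ is a periodic $\tau$-orbit of weights of $U^+_n$, then (\ref{equiv}) gives
$$
\sT^p_{x+\ka}=q^{-2(\beta_1+\dots+\beta_p,\ka)}\,\sT_x^p
$$
on these weight spaces. On the other weight spaces $\sT_{x+\ka}$ is nilpotent. So $x+\ka$ is good for all large $m$.

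Take (\ref{tw}) with $x_1=x+\ka$ and $x_2=x$. Apply it to $v_{-\nu}\ot v_{-\ka}$ in the first two factors, and keep the part of degree $-n$ in the third. We get an equation $(\mathcal L\ot1)J_n(x)=Y$, where
$$
\mathcal L(a)=a(v_{-\nu}\ot v_{-\ka})-J(x+\ka)(v_{-\nu}\ot av_{-\ka}),\qquad a\in U^+_n.
$$
Both $\mathcal L$ and $Y$ are polynomials in the $J_i(x)$, $i<n$, and the $J_i(x+\ka)$, $i\le n$. By the proof of Proposition \ref{exist}, $J^s$ satisfies the same equation, with coefficients $\mathcal L^s,Y^s$. These are regular at $s=1$, with values $\mathcal L,Y$. For $\ka,\nu\gg0$, the map $\mathcal L$ is injective, by part 2 of Lemma \ref{mirror} and (V1). Cramer's rule now proves the claim. This completes the proof of Theorem \ref{main}. \hfill\qed

\section{Applications}

\subsection{The KZ associator}

Let $t\in S^2(\g)^\g$ correspond to our form. Let $\Phi$ be the KZ associator of $(\g,t)$, normalized as in \cite{EE} and evaluated at $\hbar$ in finite dimensional $G$-modules. Let $\h=\on{Lie}S$. Then $*$ in (\ref{DTE}) is the ordinary product, and the equation only relates values of $J$ on a single coset $\la_0+\hbar\Lambda$. By a solution we mean a family of invertible $S$-invariant natural operators on tensor products of two $G$-modules, indexed by such a coset. A meromorphic solution restricts to one on a generic coset.

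\begin{corollary}
Let $\hbar\notin\pi i\QQ$. For $\h=0$, the gauge classes of solutions of (\ref{DTE}) are in bijection with the pairs $(\chi,\tau)$ of Theorem \ref{main}. For regular $S$, every gauge class comes from an admissible Belavin-Drinfeld datum over a $W$-conjugate of $S$.
\end{corollary}

{\em Proof.} Put $\la=\la_0-\hbar x$, where $x$ is the rightmost label. Then gauge classes of solutions are isomorphism classes of tensor functors with the dimensions required of a dynamical twist, defined on the category of $G$-modules with associator $\Phi$. By the Kazhdan-Lusztig theorem (\cite{KL}; see \cite{NT1} for all $\hbar\notin\pi i\QQ$), this category is tensor equivalent to $\cC$ by an equivalence which preserves characters. \hfill\qed

\subsection{Hecke symmetries}

\begin{corollary}
Let $q$ not be a root of unity, and let $\dim E=n$. Let $R\in\on{End}(E\ot E)$ satisfy the braid relation and $(R-q)(R+q^{-1})=0$. Assume that the quotient of the tensor algebra of $E$ by the ideal generated by the image of $R+q^{-1}$ has Hilbert series $(1+u)^n$. Then, in a suitable basis, $R$ is the operator $J^{-1}cJ$ on $\CC^n\ot\CC^n$, where $J=J_{\chi,\tau,1}$ is a twist for $GL_n$.
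\end{corollary}

{\em Proof.} The Hecke algebras act on the tensor powers of $E$, and the antisymmetrizer of degree $n+1$ acts by zero. By quantum Schur-Weyl duality, we get a tensor functor $F$ on polynomial modules with $F(\CC^n)=E$ and $F(c)=R$. It preserves the dimensions of the exterior powers, which generate the Grothendieck ring. So it preserves all dimensions.

Let $\delta$ be the determinant module. In the standard model, the flip $\delta\ot V\to V\ot\delta$ is a morphism. It is natural and multiplicative in $V$, and is the identity for $V=\delta$. Since $F(\delta)$ is a line, $F$ extends to $\cC$ by $F(V\ot\delta^{-k})=F(V)\ot F(\delta)^{-k}$, with the tensor structure given by the images of these flips. Now apply Theorem \ref{main}. \hfill\qed\medskip

\noindent
{\bf Remark.} Schedler \cite{Sche} identified the twists of \cite{ESS} in the vector representation with the explicit $R$-matrices of Gerstenhaber, Giaquinto and Schack. The corollary says that their list is complete.

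\end{document}
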